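# The minimax regret of nonparametric regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal rate of aggregation, or minimax regret, over a Hölder ball of smoothness $s$ in dimension $d$, for the squared loss, a bounded response and an otherwise arbitrary distribution. The rate is $n^{-2s/(2s+d)}$ for $d\le 3s$ and $n^{-2s/(2d-s)}$ for $d\ge 3s$. For $d>2s$, the best previous upper bound was $n^{-s/d}$. Misspecification therefore costs nothing up to $d=3s$, beyond the Donsker threshold $d=2s$. One estimator attains the rate with exponential deviation bounds and adapts to $s$. We also determine the effect of unlabeled data, which improve the exponent exactly when $d>3s$, and we extend the upper bound to every class with polynomially decaying Kolmogorov widths. For $d>2s$, proper estimators, local entropic complexity bounds, sequential prediction and leave-one-out prediction all miss the optimal rate by a power of $n$.

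## 1. Introduction

Let $(X,Y)$ have law $P$ on $\mathcal X\times[-1,1]$, and let $R(g)=\mathbb E(g(X)-Y)^2$. We observe $n$ independent copies of $(X,Y)$ and $m\ge0$ further independent copies of $X$. The *minimax regret* of a class $\mathcal F$ is

$$V_{n,m}(\mathcal F)=\inf_{\hat g}\sup_P\Big\{\mathbb E R(\hat g)-\inf_{f\in\mathcal F}R(f)\Big\},\qquad V_n=V_{n,0}.$$

The supremum is over all laws $P$. The infimum is over all estimators, which may be randomized and need not take values in $\mathcal F$.

Two basic questions in aggregation theory are which complexity governs $V_n$, and how much easier this problem is than sequential prediction. Mourtada, Vaškevičius and Zhivotovskiy [1] showed that the global entropic complexity of the sequential theory can be replaced by a local one. For a prior $\pi$ on bounded functions, they bound the risk of $Q$-aggregation, up to a deviation term, by

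$$\mathsf C_{\rm loc}(\beta,\pi)=\frac{\int R\,e^{-\beta R}\,d\pi}{\int e^{-\beta R}\,d\pi},\qquad \beta\asymp n .$$

We answer both questions for the standard classes of nonparametric statistics.

Let $s>0$ and $k=\lceil s\rceil-1$. The Hölder ball $\mathcal H^s$ consists of the $C^k$ functions on $[0,1]^d$ with $|\partial^\alpha f|\le1$ for $|\alpha|\le k$ and $|\partial^\alpha f(x)-\partial^\alpha f(x')|\le|x-x'|^{s-k}$ for $|\alpha|=k$. Its metric entropy at scale $\varepsilon$ is of order $\varepsilon^{-p}$, where

$$p=d/s .$$

### Previous results

If the regression function belongs to $\mathcal H^s$, the optimal rate is Stone's rate $n^{-2/(p+2)}$ [2]. Without this assumption, Rakhlin, Sridharan and Tsybakov [3] proved that every bounded class with entropy $O(\varepsilon^{-p})$ satisfies

$$V_n\lesssim n^{-2/(p+2)}\quad(p<2),\qquad V_n\lesssim n^{-1/2}\log n\quad(p=2),\qquad V_n\lesssim n^{-1/p}\quad(p>2).$$

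For $p>2$ they also constructed a class with $V_n\gtrsim n^{-1/(p-1)}$.

Rakhlin and Sridharan [4] showed that $n^{-1/p}$ is the sequential rate for $p>2$, up to logarithms. They suggested that the sequential and statistical rates agree whenever the corresponding entropies do. To our knowledge, the order of $V_n(\mathcal H^s)$ has remained unknown for every $p\ge2$.

### New results

Write $M=n+m$ and define

$$\rho=\begin{cases}n^{-2/(p+2)},&p\le3,\\[2pt] \max\big\{n^{-2/(p+2)},\ n^{-1/(p-1)},\ (nM)^{-1/(2p-1)}\big\},&p>3.\end{cases}$$

Set $\rho^+=\rho$ if $p\ne4$, and $\rho^+=\rho+n^{-1/3}(\log n)^{4/3}$ if $p=4$. Constants, including those implied by $\lesssim$ and $\asymp$, never depend on $n$, $m$, $\delta$ or $P$.

**Theorem 1.** *For all $s>0$ and $d\ge1$,*

$$\boxed{\;V_n(\mathcal H^s)\asymp\begin{cases}n^{-2s/(2s+d)},&d\le3s,\\ n^{-2s/(2d-s)},&d\ge3s.\end{cases}\;}$$

*More generally, $\rho\lesssim V_{n,m}(\mathcal H^s)\lesssim\rho^+$ for all $m\ge0$. For each integer $r\ge0$ there is one estimator $\hat g$ such that, for every $s\le r+1$, every $P$ and every $\delta\in(0,1)$, with probability at least $1-\delta$,*

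$$R(\hat g)-\inf_{f\in\mathcal H^s}R(f)\le C_{s,d,r}\Big(\rho^++\frac{\log(1/\delta)}n\Big).\tag{1}$$

For $m=0$, both $\rho$ and $\rho^+$ have the boxed order, including at $p=4$. The only gap in the theorem is a logarithmic factor at $p=4$ when unlabeled data are plentiful.

For Lipschitz functions in dimension 3, the rate improves from $n^{-1/3}$ to $n^{-2/5}$. In dimension 4 it improves from $n^{-1/4}$ to $n^{-2/7}$. When $d>3s$, unlabeled data improve the exponent, although no assumption links the design to the response. With enough unlabeled data, the threshold moves from $d=3s$ to $d=4s$.

The same rate holds well beyond Hölder balls. Consider two conditions on a class $\mathcal F$ of measurable functions $\mathcal X\to[-1,1]$.

* **(W) Widths.** For every $N\ge1$ there is a linear space of bounded measurable functions, of dimension at most $N$, that approximates every $f\in\mathcal F$ within $A_0N^{-1/p}$ in sup norm.
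* **(S) Shattering.** For every $N\ge1$ there are points $x_1,\dots,x_N$ on which $\mathcal F$ realizes every vector in $\{-\varepsilon_N,0,\varepsilon_N\}^N$. Here $\varepsilon_N=c_0N^{-1/p}$ and $0<c_0\le\frac12$.

**Theorem 2.** *Condition (W) implies $V_n(\mathcal F)\lesssim n^{-2/\max(p+2,\,2p-1)}$. Condition (S) implies the matching lower bound and, more generally, $V_{n,m}(\mathcal F)\gtrsim\rho$.*

For example, both conditions hold for the $[-1,1]$-valued 1-Lipschitz functions on any metric space with covering numbers of order $\varepsilon^{-p}$. Piecewise constant functions give (W), and Lipschitz extension from a packing gives (S).

For $p>2$, the optimal rate is polynomially smaller than $n^{-1/p}$. The next theorem shows that the standard approaches cannot reach it.

**Theorem 3.** *Let $p=d/s>2$.*

(a) *Every estimator with values in $\mathcal H^s$ has worst-case expected excess risk $\gtrsim n^{-1/p}$.*

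(b) *For every prior $\pi$ on $[-1,1]$-valued functions and every $\beta\ge1$,*
$$\sup_P\Big\{\mathsf C_{\rm loc}(\beta,\pi)-\inf_{\mathcal H^s}R\Big\}\gtrsim\beta^{-1/p}.$$

(c) *For every rule that predicts each label of a data set of size $n$ from the covariates and the other labels, some data set gives average excess loss $\gtrsim n^{-1/p}$ relative to $\mathcal H^s$.*

(d) *There is a class $\mathcal F'$ with sup-norm entropy of order $\varepsilon^{-p}$ and $V_{n,m}(\mathcal F')\gtrsim n^{-1/p}$ for all $m$.*

Since $\mathcal H^s$ is convex, (a) covers least squares and every mixture over the class, including exponential weights, star aggregation, $Q$-aggregation and the estimator of [3]. By (b), no choice of prior makes the random-design bound of [1] optimal. By (d), the bound $n^{-1/p}$ of [3] is the best possible in terms of entropy alone. Together with Theorem 1, this shows that the entropy exponent does not determine the minimax regret.

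Part (c) is the standard argument behind the sequential lower bound of [4]. Combined with (1), it separates two learning models. For $p\ge3$, the leave-one-out (transductive) sample complexity is $\gtrsim\varepsilon^{-p}$, while the agnostic PAC sample complexity is $\lesssim\varepsilon^{-(p-1/2)}+\varepsilon^{-1}\log(1/\delta)$. Dughmi, Kalayci and York [5] conjectured that these models are essentially equivalent for most natural losses. This fails for the squared loss: as $p$ is arbitrary, no additive polynomial in $1/\varepsilon$ of fixed degree closes the gap.

### The idea

At a resolution with $N$ cells, the details of a Hölder function have amplitude $N^{-1/p}$. Suppose the residual of a coarse fit has correlation $b$ with unit-amplitude functions at that resolution. Then the comparator gains about $N^{-1/p}b$ from these details.

The learner may be unable to estimate the details, but it is not restricted to small amplitudes. We show that it can find a direction weakly correlated with the residual, even when $N\gg n$. Without unlabeled data, this direction gains $\min(b^2,b^4n/N)$ for $N\le n$, and $b^4n^2/N^2$ for $N>n$. The regret is the largest difference between the two gains. Taking $b\asymp1$ and solving $N^{-1/p}=n^2/N^2$ gives the new exponent.

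Several ingredients have antecedents. Fourth powers of the signal are familiar from nonparametric testing [6]. Weak learning from very small samples was studied in [7], and averaged constant-step stochastic gradient methods in [8]. Our lower bound hides light atoms among heavier ones, a device from closeness testing [9].

## 2. Preliminaries

Let $\eta(x)=\mathbb E[Y\mid X=x]$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(P_X)$, and use a dot and $|\cdot|$ for Euclidean ones. For the upper bounds we may assume $n\ge6$. We split the labeled sample into three blocks of size $n_0=\lfloor n/3\rfloor$.

We use the following standard result [10, Theorem 5.1 and the finite-dimensional example following it].

**Lemma 1.** *Let $\mathcal G$ be a compact convex subset of a space of functions of dimension at most $q$, where $q\ge1$. Suppose its elements are bounded by $B$. For every $\ell>0$, least squares over $\mathcal G$ on $n_0$ observations returns $g$ satisfying*
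$$R(g)\le\inf_{\mathcal G}R+C_B(q+\ell)/n_0$$
*with probability at least $1-e^{-\ell}$.*

**Lemma 2.** *Let $\mathcal G$ be convex, let $g,h\in\mathcal G$, and suppose $R(g)\le\inf_{\mathcal G}R+\Delta$. Then every $f\in L^2(P_X)$ satisfies*

$$R(g)-R(f)\le2\Delta+\|f-h\|^2+2\langle\eta-g,f-h\rangle .$$

*Proof.* We have
$$R(g)-\Delta\le R\big(\tfrac{g+h}2\big)=\tfrac12R(g)+\tfrac12R(h)-\tfrac14\|g-h\|^2,$$
so $R(g)-R(h)\le2\Delta-\frac12\|g-h\|^2$. Also,
$$R(h)-R(f)=2\langle\eta-g,f-h\rangle+2\langle g-h,f-h\rangle-\|f-h\|^2 .$$
Add the two relations and use $2\langle g-h,f-h\rangle\le\frac12\|g-h\|^2+2\|f-h\|^2$. ∎

Put $N_j=2^{jd}$ and $\rho_0=n^{-2/(p+2)}$. Let $i_*$ be the largest index with $N_{i_*}\le n^{p/(p+2)}$, and let $J$ be the smallest index with $N_J\ge n^2$. Then

$$N_{i_*}^{-2/p}\asymp N_{i_*}/n\asymp\rho_0,\qquad N_J^{-1/p}\le\rho_0,\qquad J\lesssim\log n .\tag{2}$$

The gain we will obtain at level $j$ is of order

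$$\Gamma_j(b)=\begin{cases}\dfrac{b^4}{b^2+N_j/n},&N_j\le n,\\[8pt] \dfrac{n\min(N_j,M)}{N_j^2}\,b^4,&N_j>n.\end{cases}$$

The next lemma shows that the best single-level gain pays for the comparator's advantage at all levels together.

**Lemma 3.** *Let $K\ge1$ and $G\ge0$. Suppose $0\le b_j\le K$ and $\Gamma_j(b_j)\le KG$ for $i_*<j\le J$. Then*

$$K\sum_{i_*<j\le J}N_j^{-1/p}b_j\le G+C_{K,p,d}\,\rho^+ .$$

*Proof.* We may assume $G>0$. The hypotheses give

$$b_j\lesssim G^{1/2}+\min\Big\{1,\Big(\frac{GN_j}n\Big)^{1/4}\Big\}+\min\Big\{1,\Big(\frac{GN_j^2}{nM}\Big)^{1/4}\Big\}.$$

Let $\Sigma_1,\Sigma_2,\Sigma_3$ be the contributions of these three terms to $\sum N_j^{-1/p}b_j$. For $a>1/p$ and $L>0$, summing two geometric series gives

$$\sum_{j\ge0}N_j^{-1/p}\min\{1,(N_j/L)^a\}\lesssim L^{-1/p}.\tag{3}$$

By (2), $\Sigma_1\lesssim G^{1/2}\rho_0^{1/2}$. For $\Sigma_2$ there are three cases.

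* If $p<4$, a geometric series gives $\Sigma_2\lesssim N_{i_*}^{-1/p}(GN_{i_*}/n)^{1/4}\asymp G^{1/4}\rho_0^{3/4}$.
* If $p=4$, then $\Sigma_2\le J(G/n)^{1/4}=G^{1/4}(J^{4/3}n^{-1/3})^{3/4}$.
* If $p>4$, then (3) gives $\Sigma_2\lesssim(G/n)^{1/p}=G^{1/p}(n^{-1/(p-1)})^{1-1/p}$.

If $p>2$, then (3) with $a=\frac12$ gives
$$\Sigma_3\lesssim\Big(\frac G{nM}\Big)^{1/(2p)}=G^{1/(2p)}\big((nM)^{-1/(2p-1)}\big)^{1-1/(2p)} .$$
Note that $(nM)^{-1/(2p-1)}\le\rho_0$ when $2<p\le3$. If $p\le2$, the terms of $\Sigma_3$ with $N_j\le n$ are dominated by those of $\Sigma_2$, and the remaining terms sum to $O(n^{-1/p})=O(\rho_0)$.

Every contribution is thus bounded by a constant times terms of the form $G^a(\rho^+)^{1-a}$ with $0\le a<1$. Young's inequality completes the proof. ∎

## 3. Gaining from a signal that cannot be estimated

Fix the degree $r$, and put $D=\binom{d+r}d$ and $B=D+1$. At level $j$, partition $[0,1]^d$ into $N_j$ dyadic cubes. For $x$ in the cube $I$ with lower corner $x_I$, let

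$$\varphi_j(x)=D^{-1/2}\big((2^j(x-x_I))^\alpha\big)_{|\alpha|\le r}\in\mathbb R^D .$$

Then $|\varphi_j|\le1$. A family $w=(w_I)$ of vectors in $\mathbb R^D$ defines a piecewise polynomial, $v_w(x)=w_I\cdot\varphi_j(x)$ for $x\in I$. Let
$$\mathcal P_j=\{v_w:\max_I|w_I|\le1\}.$$

For $f\in\mathcal H^s$ with $s\le r+1$, let $f_j$ equal on each cube $I$ the degree-$k$ Taylor polynomial of $f$ at $x_I$. Put $f_{-1}=0$. Then

$$f_j\in D\,\mathcal P_j,\qquad\|f-f_j\|_\infty\le CN_j^{-1/p},\qquad f_j-f_{j-1}\in CN_j^{-1/p}\,\mathcal P_j .\tag{4}$$

The first statement follows from the bounds on the derivatives, and the second from Taylor's theorem. The third follows from the second and the equivalence of norms on polynomials of degree at most $r$.

**The correction.** Fix a function $g$ with $|g|\le D$, a level $j$, an integer $T\ge2$, and $\theta,\gamma\in(0,1]$. Let $(X_t,Y_t)_{t\le T}$ be i.i.d. with law $P$. Let $\omega_t$ be i.i.d. Bernoulli($\theta$) variables, independent of these pairs. Put

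$$\xi_t=\omega_t\,(Y_t-g(X_t))\,\varphi_j(X_t)/B .$$

Then $|\xi_t|\le\omega_t$, and the label $Y_t$ is needed only when $\omega_t=1$. Let $I_t$ be the cube containing $X_t$. Starting from $w_0=0$, update only that cube:

$$w_{t,I_t}=(1-\gamma)w_{t-1,I_t}+\gamma\xi_t .$$

The output is $u=Bv_{\bar w}$, where $\bar w=\frac1T\sum_{t=1}^Tw_{t-1}$. Every $w_{t,I}$ has norm at most 1, so $|u|\le B$.

**Lemma 4.** *Let*
$$b=\sup_{v\in\mathcal P_j}\langle\eta-g,v\rangle,\qquad S_0=\frac{b^2}{1+N_j/(\gamma T)}.$$
*For every $\ell>0$, with probability at least $1-2e^{-\ell}$,*

$$\max_{0\le\tau\le1}\{R(g)-R(g+\tau u)\}\ge c\,\theta\,\frac{S_0^2}{S_0+\gamma}-C\frac\ell T,$$

*where $c,C>0$ depend only on $B$.*

*Proof.* Let $q_I=P_X(I)$ and $\mu_I=\mathbb E[(Y-g(X))\varphi_j(X)/B\mid X\in I]$. Cubes of mass zero can be ignored. We have $|\mu_I|\le1$ and $b=B\sum_Iq_I|\mu_I|$. Define

$$A=\frac1T\sum_{t=1}^T\sum_Iq_I\,\mu_I\cdot w_{t-1,I},\qquad Q=\frac1T\sum_{t=1}^T\sum_Iq_I|w_{t-1,I}|^2 .$$

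Then $\langle\eta-g,u\rangle=B^2A$, and Jensen's inequality gives $\|u\|^2\le B^2Q$. Hence

$$R(g)-R(g+\tau u)\ge B^2(2\tau A-\tau^2Q).\tag{5}$$

Write $\mathbb E_{t-1}$ for expectation given the first $t-1$ steps, and let $z_t=w_{t-1,I_t}$. We use a standard martingale inequality. If $Z_t$ is adapted, $|Z_t|\le K$ and $0<\lambda\le1/(2K)$, then with probability at least $1-e^{-\ell}$,

$$\sum_t(Z_t-\mathbb E_{t-1}Z_t)\le\lambda\sum_t\mathbb E_{t-1}Z_t^2+\ell/\lambda .\tag{6}$$

It follows from $e^y\le1+y+y^2$ for $y\le1$ and Markov's inequality.

*Step 1: an upper bound on $Q$.* The increment of $\sum_I|w_{t,I}|^2$ at step $t$ is
$$-\gamma(2-\gamma)|z_t|^2+2\gamma(1-\gamma)z_t\cdot\xi_t+\gamma^2|\xi_t|^2\le\gamma U_t,$$
where $U_t=-|z_t|^2+2(1-\gamma)z_t\cdot\xi_t+\gamma\omega_t$. Since $w_0=0$, we get $\sum_tU_t\ge0$.

Also $|U_t|\le3$ and $U_t^2\le18|z_t|^2+2\gamma\omega_t$. Applying (6) with $\lambda=1/36$ gives
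$$0\le-Q+2(1-\gamma)\theta A+\gamma\theta+\tfrac1{36}(18Q+2\gamma\theta)+36\ell/T .$$
Put $a=A/\theta$, $a_+=\max(a,0)$ and $y=\ell/(\theta T)$. Since $\theta\le1$, with probability at least $1-e^{-\ell}$,

$$Q\le\theta\,(4a_++3\gamma+72y).\tag{7}$$

*Step 2: a lower bound on $A$.* Let $\alpha_{t,I}=1-(1-\gamma q_I)^{T-t}\in[0,1]$, and define

$$S=\frac1T\sum_{t=1}^T\sum_Iq_I\alpha_{t,I}|\mu_I|^2,\qquad\Psi_t=\frac1\gamma\sum_I\alpha_{t,I}\,\mu_I\cdot w_{t,I},\qquad Z_t=\alpha_{t,I_t}\,\mu_{I_t}\cdot(\xi_t-z_t).$$

The number $S$ is deterministic, and $\Psi_0=\Psi_T=0$. Because $\alpha_{t-1,I}-\alpha_{t,I}=\gamma q_I(1-\alpha_{t,I})$,
$$\Psi_t-\Psi_{t-1}=Z_t-\sum_Iq_I(1-\alpha_{t,I})\,\mu_I\cdot w_{t-1,I}.$$
Moreover,
$$\mathbb E_{t-1}Z_t=\sum_Iq_I\alpha_{t,I}\big(\theta|\mu_I|^2-\mu_I\cdot w_{t-1,I}\big).$$
Summing over $t$ gives the identity
$$TA=\theta TS+\sum_t(Z_t-\mathbb E_{t-1}Z_t).$$

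We have $|Z_t|\le2$ and $Z_t^2\le2\alpha_{t,I_t}|\mu_{I_t}|^2\omega_t+2|z_t|^2$. Thus $\sum_t\mathbb E_{t-1}Z_t^2\le2T(\theta S+Q)$. Apply (6) to $-Z_t$. For any fixed $\lambda\in(0,\frac14]$, with probability at least $1-e^{-\ell}$,

$$a\ge(1-2\lambda)S-2\lambda Q/\theta-y/\lambda .\tag{8}$$

*Step 3: the gain in terms of $S$.* We claim that with probability at least $1-2e^{-\ell}$,

$$\max_{0\le\tau\le1}\{R(g)-R(g+\tau u)\}\ge\frac{B^2\theta}{12}\Big(\frac{S^2}{S+\gamma}-384y\Big).\tag{9}$$

If $S^2/(S+\gamma)<384y$, take $\tau=0$. Otherwise choose $\lambda=S/(48(S+\gamma))\le1/48$. Then
$$6\lambda\gamma\le S/8,\qquad 144\lambda y\le y/\lambda\le S/8 .$$
Substituting (7) into (8) gives
$$\tfrac76a_+\ge\big(\tfrac{23}{24}-\tfrac38\big)S=\tfrac7{12}S,$$
so $a\ge S/2$. Since $y\le S/384$, we have $72y\le a$, and (7) becomes $Q\le\theta(5a+3\gamma)$. With $\tau=a/(5a+3\gamma)$ in (5), the gain is at least
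$$\frac{B^2\theta a^2}{5a+3\gamma}\ge\frac{B^2\theta S^2}{12(S+\gamma)} .$$
This proves (9).

*Step 4: from $S$ to $b$.* At least $T/3$ indices satisfy $1\le t\le T/2$. For these,
$$\alpha_{t,I}\ge1-e^{-\gamma Tq_I/2}\ge\tfrac13\min(1,\gamma Tq_I).$$
Hence $9S\ge\sum_Iq_I|\mu_I|^2\min(1,\gamma Tq_I)$. By Cauchy–Schwarz,
$$\frac{b^2}{B^2}\le9S\sum_I\frac{q_I}{\min(1,\gamma Tq_I)}\le9S\Big(1+\frac{N_j}{\gamma T}\Big).$$
So $S\ge S_0/(9B^2)$. Since $S\mapsto S^2/(S+\gamma)$ is increasing, (9) proves the lemma. ∎

## 4. The upper bound in Theorem 1

### The estimator

**Stage 1.** For each level $i$ with $N_i\le n$, let $g_i$ be the least squares estimator over $D\,\mathcal P_i$ on the first block.

**Stage 2.** For each such $i$ and each $j$ with $i<j\le J$, compute the level-$j$ correction $u_{ij}$ of $g_i$, as follows.

* If $N_j\le n$ or $m\le n$, use the second block with $T=n_0$, $\theta=1$ and $\gamma=\min(1,N_j/n)$.
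* Otherwise use $T=\min(N_j,m)$, $\theta=n_0/(2T)$ and $\gamma=1$. At step $t$, read the next pair of the second block if $\omega_t=1$, and the next unlabeled point if $\omega_t=0$. If the second block runs out, set $u_{ij}=0$.

The same data are reused for different pairs $(i,j)$.

**Stage 3.** Let $\hat g$ be the least squares estimator, on the third block, over the convex hull of all the functions $g_i$ and $g_i+u_{ij}$.

The procedure depends on neither $s$ nor $\delta$. It requires only convex least squares problems and $O(\log^2n)$ passes over the data.

### Proof of (1)

Put $\ell=\log((3J+2)/\delta)$. By (2), $(J^2+\ell)/n\lesssim\rho_0+\log(1/\delta)/n$. Since $|\hat g|\le2B$, the claim is trivial if $\ell>n_0/6$. Assume therefore that $\ell\le n_0/6$.

Let $g=g_{i_*}$, and define
$$b_j=\sup_{v\in\mathcal P_j}\langle\eta-g,v\rangle\le B,\qquad G_0=\max_{i_*<j\le J}\ \max_{0\le\tau\le1}\{R(g)-R(g+\tau u_{i_*j})\}\ge0 .$$

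Condition on the first block. With an unlimited supply of labeled pairs, each Stage 2 stream would have exactly the law assumed in Lemma 4. By Chernoff's bound, the actual supply runs out with probability at most $e^{-n_0/6}\le e^{-\ell}$. So the conclusion of Lemma 4 holds for all $i_*<j\le J$ with probability at least $1-3Je^{-\ell}$.

We now evaluate that conclusion.

* If $N_j\le n$, then $\theta=1$, $\gamma=N_j/n$ and $S_0\asymp b_j^2$.
* If $N_j>n$, then $\gamma=1$, $T\asymp\min(N_j,M)$, $\theta\asymp n/T$ and $S_0\asymp b_j^2T/N_j\lesssim1$.

In both cases $\theta S_0^2/(S_0+\gamma)\asymp\Gamma_j(b_j)$ and $T\ge n_0$. Therefore

$$\Gamma_j(b_j)\lesssim G_0+\ell/n\qquad(i_*<j\le J).\tag{10}$$

By Lemma 1 and (2), with probability at least $1-e^{-\ell}$, the excess risk of $g$ over $D\,\mathcal P_{i_*}$ is $O(\rho_0+\ell/n)$. Let $f\in\mathcal H^s$. Apply Lemma 2 with $h=f_{i_*}$, and write
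$$f-f_{i_*}=(f-f_J)+\sum_{i_*<j\le J}(f_j-f_{j-1}).$$
Using (4) and (2), and then (10) and Lemma 3, we obtain

$$R(g)-R(f)\le C\Big(\rho_0+\frac\ell n\Big)+C\sum_{i_*<j\le J}N_j^{-1/p}b_j\le G_0+C'\Big(\rho^++\frac\ell n\Big).\tag{11}$$

This holds for all $f\in\mathcal H^s$ on the same event.

The convex hull in Stage 3 contains every $g+\tau u_{i_*j}$ with $0\le\tau\le1$, and it lies in a space of dimension at most $(J+1)^2$. Apply Lemma 1 conditionally on the first two stages. With probability at least $1-e^{-\ell}$,
$$R(\hat g)\le R(g)-G_0+C(J^2+\ell)/n .$$
Adding this to (11) cancels $G_0$. The total failure probability is at most $(3J+2)e^{-\ell}=\delta$, which proves (1). Integrating over $\delta$ gives $V_{n,m}(\mathcal H^s)\lesssim\rho^+$. ∎

## 5. The upper bound in Theorem 2

Here $m=0$. We use (2) and Lemma 3 with $N_j=2^j$.

Let $E_j$ be the space given by (W) for $N=N_j$, and let $f_j\in E_j$ be the approximant of $f\in\mathcal F$. On the first block, let $g$ be the least squares estimator over $\{v\in E_{i_*}:\|v\|_\infty\le1+A_0\}$. This set contains every $f_{i_*}$. Let $\Delta$ be the excess risk of $g$ over this set. Lemma 1 gives $\mathbb E\Delta\lesssim\rho_0$.

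In this section put $B=2+A_0$, so that $|Y-g(X)|\le B$. Let $H_j=E_j+E_{j-1}$ and
$$b_j=\sup\{\langle\eta-g,v\rangle:v\in H_j,\ \|v\|_\infty\le1\}\le B .$$
As in (11), Lemma 2 gives

$$R(g)-\inf_{\mathcal F}R\le2\Delta+C\rho_0+C\sum_{i_*<j\le J}N_j^{-1/p}b_j .\tag{12}$$

**A correction at level $j$.** Condition on the first block. Since $\dim H_j\le2N_j$, John's theorem provides a Euclidean norm on $H_j$ with
$$\|v\|_\infty\le|v|\le\sqrt{2N_j}\,\|v\|_\infty .$$
Point evaluation therefore has the form $v(x)=v\cdot\varphi(x)$, with $\varphi(x)\in H_j$ and $|\varphi(x)|\le1$.

Let $T=n_0$ and $\gamma=\min(1,N_j/n)$. On the second block, start from $w_0=0$ and run
$$w_t=w_{t-1}+\gamma(e_t-z_t)\varphi(X_t),\qquad e_t=Y_t-g(X_t),\qquad z_t=w_{t-1}(X_t).$$
Put $u_j=\frac1T\sum_{t=1}^Tw_{t-1}$ and $S=\mathbb E\langle\eta-g,u_j\rangle$.

Let $h=\mathbb E[e_1\varphi(X_1)]$ and $\Sigma=\mathbb E[\varphi(X_1)\otimes\varphi(X_1)]$, so that $0\preceq\Sigma\preceq\mathrm{Id}$. By independence, $\mathbb Ew_t=(\mathrm{Id}-\gamma\Sigma)\mathbb Ew_{t-1}+\gamma h$. Hence $S=h\cdot\psi(\Sigma)h$, where
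$$\psi(\lambda)=\frac1T\sum_{t=0}^{T-1}\frac{1-(1-\gamma\lambda)^t}\lambda\ge\frac{\min(1,\gamma T\lambda)}{9\lambda}\ge\frac19\Big(\lambda+\frac1{\gamma T}\Big)^{-1}.$$
The first inequality is proved as in Step 4 above, and the values at $\lambda=0$ are defined by continuity. In particular $S\ge0$. By Cauchy–Schwarz, every $v\in H_j$ satisfies
$$\langle\eta-g,v\rangle^2=(h\cdot v)^2\le9S\Big(\|v\|^2+\frac{|v|^2}{\gamma T}\Big).$$
It follows that

$$b_j^2\le9S\Big(1+\frac{2N_j}{\gamma T}\Big).\tag{13}$$

Next,
$$|w_t|^2-|w_{t-1}|^2\le2\gamma(e_t-z_t)z_t+\gamma^2(e_t-z_t)^2\le\gamma\big(-z_t^2+2(1-\gamma)e_tz_t+\gamma B^2\big).$$
Summing, taking expectations and using Jensen's inequality, we get $\mathbb E\|u_j\|^2\le2S+\gamma B^2$. With $\tau_j=S/(2S+\gamma B^2)$, this gives

$$R(g)-\mathbb ER(g+\tau_ju_j)\ge G_j:=\frac{S^2}{2S+\gamma B^2}\gtrsim\Gamma_j(b_j).\tag{14}$$

The last step uses (13), which gives $S\gtrsim b_j^2$ if $N_j\le n$, and $S\gtrsim b_j^2n/N_j$ otherwise.

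**Combining the corrections.** We use the Forster–Warmuth estimator [11]; see also [12]. For an arbitrary covariate in $\mathbb R^q$, a response bounded by $B$ and $n_0$ observations, its expected excess risk over all linear functions is at most $2B^2q/n_0$.

Apply it on the third block, with covariate $(u_j(X))_{i_*<j\le J}$ and response $Y-g(X)$. Let $\hat g$ be $g$ plus the resulting predictor. This does not require knowing the $\tau_j$. With $G=\max_jG_j$, (14) gives
$$\mathbb E[R(\hat g)\mid\text{first block}]\le R(g)-G+2B^2J/n_0 .$$
By (12), (14) and Lemma 3, $R(g)-\inf_{\mathcal F}R\le2\Delta+G+C\rho^+$. Adding and taking expectations yields
$$V_n(\mathcal F)\lesssim\rho^+\asymp n^{-2/\max(p+2,\,2p-1)}.\qquad∎$$

## 6. The lower bounds in Theorems 1 and 2

The ball $\mathcal H^s$ satisfies (S): place disjoint smooth bumps of width $\asymp N^{-1/d}$ and height $c_0N^{-s/d}$ on a grid. It therefore suffices to prove that (S) implies $V_{n,m}\gtrsim\rho$.

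Write $\varepsilon=\varepsilon_N$. Clipping can only reduce the risk, so we may assume that estimators take values in $[-1,1]$.

### The term $n^{-2/(p+2)}$

This is the classical argument. For $\sigma\in\{\pm1\}^N$, let $X$ be uniform on $x_1,\dots,x_N$, and let $Y\in\{\pm1\}$ have mean $\varepsilon\sigma_a$ at $x_a$. The excess risk equals $\frac1N\sum_a(\hat g(x_a)-\varepsilon\sigma_a)^2$.

Flipping one sign changes the law of the data by $O(n\varepsilon^2/N)$ in Kullback–Leibler divergence. For $N=\lceil Cn^{p/(p+2)}\rceil$ with $C$ large, this is at most 1. Assouad's lemma [13, Theorem 2.12] gives $V_{n,m}\gtrsim\varepsilon^2\asymp n^{-2/(p+2)}$.

This settles $p\le3$. It also settles any bounded range of $n$, uniformly in $m$. From now on, $p>3$ and $n$ is large.

### The term $n^{-1/(p-1)}$

This is the exponent obtained in [3]. Let $P_\sigma$ be the uniform law on the pairs $(x_a,\sigma_a)$, $a\le N$. By (S),

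$$\inf_{\mathcal F}R\le(1-\varepsilon)^2\le1-\varepsilon\qquad\text{under every }P_\sigma .\tag{15}$$

Draw $\sigma$ uniformly. At a point whose label was not observed, every prediction has expected loss at least 1. Thus $\mathbb ER(\hat g)\ge1-n/N$, and $V_{n,m}\ge c_0N^{-1/p}-n/N$. Taking $N=\lceil Cn^{p/(p-1)}\rceil$ with $C$ large gives $V_{n,m}\gtrsim n^{-1/(p-1)}$.

### The term $(nM)^{-1/(2p-1)}$

We may assume $M\le n^{p/(p-1)}$, since otherwise the previous term is larger. In the previous construction, the learner gains $n/N$ by memorizing labels. We now add decoy points at which memorizing is harmful.

**The prior.** Let $N\ge2M$ and $\kappa=M/N$. Independently for each $a\le N$, draw a weight $q_a$ and a mean $\eta_a$ as follows.

* With probability $1-\kappa$, the point is *light*: $q_a=1/N$ and $\eta_a$ is a uniform sign.
* With probability $\kappa$, the point is a *decoy*: $q_a=1/M$ and $\eta_a=0$.

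Let $W=\sum_aq_a$. Then $W\ge1$ and $\mathbb EW\le2$. Under the random law $P$, we have $X=x_a$ with probability $q_a/W$, and $Y\in\{\pm1\}$ has conditional mean $\eta_a$.

**Poissonization.** Given $(q_a,\eta_a)_{a\le N}$, draw independent counts
$$K_a^\pm\sim\mathrm{Poi}\big(nq_a(1\pm\eta_a)\big),\qquad K_a^0\sim\mathrm{Poi}(2Mq_a).$$
They count copies of $(x_a,\pm1)$ and unlabeled copies of $x_a$. In random order, these form an i.i.d. labeled sample of size $\mathrm{Poi}(2nW)$ and an i.i.d. unlabeled sample of size $\mathrm{Poi}(2MW)$. Since $W\ge1$, the two sizes are at least $n$ and $m$, except with probability at most $2e^{-n/4}$.

Take any estimator, and let $v\ge0$ be its worst-case expected excess risk. Run it on the first $n$ labeled and $m$ unlabeled points, and output zero if there are too few. Call the result $\hat g$. Given the weights and means, its expected excess risk is at most $v+2e^{-n/4}$. Hence

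$$\mathbb E\Big[W\big(R(\hat g)-\inf_{\mathcal F}R\big)\Big]\le2v+4e^{-n/4}.\tag{16}$$

**The comparator's gain.** Every function $g$ satisfies
$$W\big(R(0)-R(g)\big)=\sum_aq_a\big(2\eta_ag(x_a)-g(x_a)^2\big).$$
By (S), some $f\in\mathcal F$ has $f(x_a)=\varepsilon\eta_a$ for all $a$. Therefore

$$\mathbb E\Big[W\big(R(0)-\inf_{\mathcal F}R\big)\Big]\ge(1-\kappa)(2\varepsilon-\varepsilon^2)\ge\varepsilon/2 .\tag{17}$$

**The learner's gain.** Let $Z_a=(K_a^+,K_a^-,K_a^0)$. The triples $(q_a,\eta_a,Z_a)$ are i.i.d., and $\hat g$ depends only on the counts and on independent randomness. Condition on these, and maximize each quadratic in $\hat g(x_a)$. This gives

$$\mathbb E\big[W(R(0)-R(\hat g))\big]\le N\sum_z\frac{\big(\mathbb E[q_1\eta_1\mathbf 1_{Z_1=z}]\big)^2}{\mathbb E[q_1\mathbf 1_{Z_1=z}]} .$$

Only light points contribute to the numerator, and a light point never shows both labels. When no label is seen, the numerator vanishes by symmetry. So only $z=(k,0,l)$ and $z=(0,k,l)$ with $k\ge1$ remain. For these,

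$$\big|\mathbb E[q_1\eta_1\mathbf 1_{Z_1=z}]\big|\le\frac1{2N}\,\frac{(2n/N)^k(2\kappa)^l}{k!\,l!},\qquad\mathbb E[q_1\mathbf 1_{Z_1=z}]\ge\frac{e^{-4}}N\,\frac{(n/M)^k\,2^l}{k!\,l!}.$$

The second bound keeps only the decoy contribution, and uses $\kappa/M=1/N$ and $n\le M$. Now sum over $k\ge1$ and $l\ge0$. Since $4nM/N^2\le1$ and $\kappa\le\frac12$,

$$\mathbb E\big[W(R(0)-R(\hat g))\big]\le\frac{e^4}2\big(e^{4nM/N^2}-1\big)e^{2\kappa^2}\le400\,\frac{nM}{N^2}.\tag{18}$$

**Conclusion.** Combining (16), (17) and (18),
$$2v+4e^{-n/4}\ge\tfrac12c_0N^{-1/p}-400\,nM/N^2 .$$
Take $N=\lceil C(nM)^{p/(2p-1)}\rceil$ with $C\ge2$ large. The assumption $M\le n^{p/(p-1)}$ ensures $N\ge2M$. The right side is at least $c(nM)^{-1/(2p-1)}$. This is at least $cn^{-1/(p-1)}$, so it dominates $e^{-n/4}$ for large $n$. Thus $V_{n,m}\gtrsim(nM)^{-1/(2p-1)}$.

Theorems 1 and 2 are now proved. ∎

## 7. Proof of Theorem 3

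In (a)–(c), $\sigma$ is uniform on $\{\pm1\}^N$, and we use the laws $P_\sigma$ and the bound (15).

**(a)** Let $O$ be the set of indices whose labels are observed. It is independent of $\sigma$, and $|O|\le n$. We have $R(\hat g)\ge1-\frac2N\sum_a\sigma_a\hat g(x_a)$, and the terms with $a\notin O$ have mean zero.

Let $O_I=\{a\in O:x_a\in I\}$. Conditionally on $O$,
$$\mathbb E\sup_{v\in\mathcal P_j}\sum_{a\in O}\sigma_av(x_a)=\sum_I\mathbb E\Big|\sum_{a\in O_I}\sigma_a\varphi_j(x_a)\Big|\le\sum_I|O_I|^{1/2}\le\min\big(n,\sqrt{nN_j}\big).$$
By (4), and by (3) with $a=\frac12>\frac1p$,
$$\mathbb E\sup_{f\in\mathcal H^s}\sum_{a\in O}\sigma_af(x_a)\lesssim n^{1-1/p}.$$
So any $\hat g\in\mathcal H^s$ has expected excess risk at least $c_0N^{-1/p}-Cn^{1-1/p}/N$. Take $N$ to be a large constant multiple of $n$.

**(b)** Take $N=\lceil16\beta\rceil$ and $\tau=2\beta/N\le\frac18$. For a function $h$, write $h_a=h(x_a)$. Under $P_\sigma$,
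$$R(h)=1+\frac1N\sum_a(h_a^2-2\sigma_ah_a).$$
Fix $a$ and all signs except $\sigma_a$. The probability measure proportional to $e^{-\beta R}\pi$ is $\nu_{\tau\sigma_a}$, where $\nu_t\propto e^{th_a}\nu_0$ and $\nu_0$ does not depend on $\sigma_a$. Since $|h_a|\le1$, we have $d\nu_t/d\nu_{\pm\tau}\le e^{4\tau}$ for $|t|\le\tau$.

The average over $\sigma_a$ of $2\sigma_a\int h_a\,d\nu_{\tau\sigma_a}$ is therefore
$$\int h_a\,d\nu_\tau-\int h_a\,d\nu_{-\tau}=\int_{-\tau}^\tau\operatorname{Var}_{\nu_t}(h_a)\,dt\le2\tau e^{4\tau}\min_\pm\int h_a^2\,d\nu_{\pm\tau}.$$
As $2\tau e^{4\tau}<1$, each term $h_a^2-2\sigma_ah_a$ has nonnegative average. Hence $\mathbb E_\sigma\mathsf C_{\rm loc}(\beta,\pi)\ge1$. By (15), the average gap is at least $\varepsilon_N\asymp\beta^{-1/p}$.

**(c)** Use the data set $(x_a,\sigma_a)_{a\le n}$, so that $N=n$. Each label is independent of the others, so each prediction has expected loss at least 1. By (15), the expected average excess loss is at least $\varepsilon_n$.

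**(d)** Let $\mathcal X$ be the disjoint union of the spaces $\mathbb F_2^k$, $k\ge1$. For $a\in\mathbb F_2^k$, let $f_{k,a}(x)=k^{-1/p}(-1)^{a\cdot x}$ on $\mathbb F_2^k$, and let $f_{k,a}$ vanish elsewhere. Let $\mathcal F'$ consist of these functions and zero.

The functions with $k\le\varepsilon^{-p}$, together with zero, form an $\varepsilon$-separated $\varepsilon$-cover in sup norm. So the entropy is of order $\varepsilon^{-p}$.

Now take $k=2n$. Draw $a$ uniformly, let $X$ be uniform on $\mathbb F_2^k$, and let $Y=(-1)^{a\cdot X}$. The span of the labeled covariates has mass at most $2^{-n}$. Outside this span, the label is a uniform sign given all the data. Thus $\mathbb ER(\hat g)\ge1-2^{-n}$, while $R(f_{k,a})\le1-k^{-1/p}$. Consequently
$$V_{n,m}(\mathcal F')\ge(2n)^{-1/p}-2^{-n}\gtrsim n^{-1/p}.\qquad∎$$
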